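\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spec}{sp}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\prob}{\mathrm{Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem*{known}{Theorem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
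\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\title{Choquet simplices of group traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that not every metrisable Choquet simplex is the trace space of the $\cs$-algebra of a countable group. Obstructions already appear for the simplex whose vertices are two points $a,b$ and a sequence converging to $\theta a+(1-\theta)b$, where $0<\theta\le\frac12$. This is the trace space of a full group $\cs$-algebra, or of a reduced one, or the simplex of invariant measures of an algebraic action, exactly when $1/\theta$ is a prime power. Turning to Bauer simplices, we realise all those with zero-dimensional boundary and exhibit a one-dimensional continuum that is not the character space of any countable group. We also prove that a closed connected manifold of dimension at most three is a character space only if it is a torus, in which case the group is free abelian. For finitely generated groups, this holds in every dimension.
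\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

This article concerns the range of the trace space as an invariant of countable groups. A `trace' on a group $G$ is a normalised, positive definite, conjugation-invariant function, and a `character' is an extreme trace. The set $\Tr(G)$ of traces is the tracial state space of the full group $\cs$-algebra $\cs(G)$, and Thoma \cite{Thoma} showed that it is a metrisable Choquet simplex. Its extreme boundary $\Ch(G)$, the \emph{Thoma dual}, generalises both the Pontryagin dual of an abelian group and the set of irreducible characters of a finite one (see \cite{BH}).

For $\cs$-algebras in general, and for dynamical systems, the range has long been known.

\begin{known}[\cite{Goodearl,Blackadar,Downarowicz}]
Every metrisable Choquet simplex is the trace space of a simple unital AF algebra, and is the simplex of invariant measures of a minimal subshift.
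\end{known}

The realisation problem for groups asks whether every metrisable Choquet simplex is also of the form $\Tr(G)$. Recent work has uncovered a wide variety of such simplices. Groups with property (T) give Bauer simplices \cite{KS,LSV}, whereas nonabelian free groups give the Poulsen simplex \cite{OSV} (see \cite{ISV,GIV} for free products and surface groups). In particular, every metrisable simplex is a closed \emph{face} of some $\Tr(G)$. The closest that we know of to a realisation theorem is due to Dudko and Medynets \cite{DM}. They show that each ergodic measure of a minimal Cantor system determines a character of the derived topological full group, and that the remaining characters are the finite products of these, together with the trivial and regular ones. A prescribed simplex thus appears, but with all of these products attached. We are not aware of any metrisable simplex having been shown not to occur.

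We solve the problem in the negative, and it is the presence of products that is responsible. For $\theta\in(0,1)$, let $\Delta_\theta$ be the simplex whose extreme points are two points $a,b$ and a sequence converging to $\theta a+(1-\theta)b$ (see Definition~\ref{def:delta}). These are the most elementary non-Bauer simplices, and $\Delta_\theta\cong\Delta_{1-\theta}$. Whether one of them comes from a group turns out to be a matter of arithmetic (see Theorems~\ref{thm:weights} and~\ref{thm:models}). Below, an \emph{algebraic action} is an action of a countable group by automorphisms of a compact metrisable abelian group.

\begin{thm} \label{thmA}
The following are equivalent for $\theta\in(0,\frac12]$:
\begin{enumerate}[(i)]
\item $\Delta_\theta$ is the trace space of $\cs(G)$ for some countable group $G$;
\item $\Delta_\theta$ is the trace space of $\cs_r(G)$ for some countable group $G$;
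\item $\Delta_\theta$ is the simplex of invariant probability measures of an algebraic action;
\item $1/\theta$ is a prime power.
\end{enumerate}
\end{thm}

So $\Delta_{1/5}$ and $\Delta_{1/7}$ are trace spaces of group $\cs$-algebras, while $\Delta_{1/6}$ and $\Delta_{2/5}$ are not. A semicontinuity argument shows that $a-b$ must be a multiple of an indicator function. We then adapt the method behind Host's idempotent theorem \cite{Host} to find a finite group of order $1/\theta$ whose nonidentity elements are permuted transitively by automorphisms.

This obstruction says nothing about Bauer simplices, for which the question is which compact metrisable spaces are homeomorphic to some $\Ch(G)$. Here there are topological obstructions instead (see Theorem~\ref{thm:manifold}).

\begin{thm} \label{thmB}
Let $G$ be a countable group and $n\in\nn$. Suppose either that $n\le3$ or that the abelianisation of $G$ is finitely generated. Then, $\Ch(G)$ is a closed connected $n$-manifold if and only if $G\cong\zz^n$.
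\end{thm}

In particular, the Bauer simplex $\prob(S^2)$ is not of the form $\Tr(G)$, and $\zz^n$ is determined among finitely generated groups by its trace space alone. The alternative hypotheses serve only to supply an instance of the Hilbert--Smith conjecture. A proof of that conjecture in all dimensions is given in the recent preprint \cite{OpenAI}, and with it they can be dropped (see Remark~\ref{rem:hs}). None of our stated theorems relies on that preprint.

Finally, we locate the dimension in which obstructions first arise (see Theorem~\ref{thm:models} and Corollary~\ref{cor:cook}).

\begin{thm} \label{thmC}
Every nonempty zero-dimensional compact metrisable space is homeomorphic to $\Ch(G)$ for some countable group $G$. There is a one-dimensional continuum that is not.
\end{thm}

\subsection*{Organisation} Section~\ref{section:products} sets up a common framework for the three kinds of simplex in Theorem~\ref{thmA} and establishes the semicontinuity principle (Proposition~\ref{prop:ideal}). In Section~\ref{section:weights}, we show that the prime power condition is necessary. The constructions that complete Theorem~\ref{thmA} and give the first half of Theorem~\ref{thmC} are in Section~\ref{section:models}. Section~\ref{section:boundaries} treats compact character spaces and contains the proofs of Theorem~\ref{thmB} and the second half of Theorem~\ref{thmC}.

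\begin{notation}
The following conventions are in force throughout.
\begin{itemize}
\item Groups not described as compact are countable and discrete, with identity $e$. The field with $q$ elements is $\ff_q$, and $F(I)$ is the free group on a set $I$.
\item For functions on a group, $\varphi\ge\psi$ means that $\varphi-\psi$ is positive definite. Such functions are extended linearly to the group ring and are multiplied pointwise. The indicator function of a set $D$ is $1_D$, and $1$ is the trivial character.
\item For a trace $\tau$ on a group $N$, we write $(M_\tau,\tau)$ for the tracial von Neumann algebra given by the GNS construction, $(u_g)_{g\in N}$ for its canonical unitaries and $\|\cdot\|_2$ for the norm of $L^2(M_\tau)$.
\item For a subgroup $H\le N$, the projection onto the vectors fixed by $u_h$ for all $h\in H$ is denoted by $P_H\in M_\tau$.
\item The trace space of a unital $\cs$-algebra $A$ is $T(A)$, and $\prob(X)$ is the simplex of Borel probability measures on a compact metrisable space $X$.
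\item Manifolds are topological, and `closed' means compact and without boundary.
\end{itemize}
\end{notation}

\section{Tracial products} \label{section:products}

\subsection{Invariant traces}

\begin{definition}
A \emph{pair} $(N,\Lambda)$ consists of a countable group $N$ and a countable subgroup $\Lambda\le\Aut(N)$ that contains the inner automorphisms. We write $\Tr_\Lambda(N)$ for the set of $\Lambda$-invariant traces on $N$, with the topology of pointwise convergence, and $\Ch_\Lambda(N)$ for its set of extreme points.
\end{definition}

We recall some standard facts (see \cite[Chapter 11]{BH} and \cite{LSV}). For $\tau\in\Tr_\Lambda(N)$, the group $\Lambda$ acts on $(M_\tau,\tau)$, and the fixed point algebra $M_\tau^\Lambda$ is central. The invariant functions $\psi$ with $0\le\psi\le\tau$ are those of the form $g\mapsto\tau(zu_g)$ for positive contractions $z\in M_\tau^\Lambda$. Consequently, $\Tr_\Lambda(N)$ is a metrisable Choquet simplex, and $\tau$ is extreme if and only if $M_\tau^\Lambda=\cc1$, or equivalently if and only if the invariant vectors of $L^2(M_\tau)$ are the scalars. We write $m_\tau$ for the measure on $\Ch_\Lambda(N)$ that represents $\tau$.

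\begin{example} \label{ex:pairs}
All of the simplices in Theorem~\ref{thmA} come from pairs.
\begin{enumerate}[1.]
\item If $\Lambda$ is the group of inner automorphisms of $G$, then $\Tr_\Lambda(G)=\Tr(G)\cong T(\cs(G))$.
\item Let $N$ be the amenable radical of $G$ and $\Lambda$ the image of $G$ in $\Aut(N)$. Every trace on $\cs_r(G)$ vanishes on $G\setminus N$ by \cite[Theorem 4.1]{BKKO}. Conversely, every invariant trace on $\cs(N)=\cs_r(N)$ extends to $\cs_r(G)$ via the conditional expectation. Hence, $T(\cs_r(G))\cong\Tr_\Lambda(N)$.
\item If $N$ is abelian, then Bochner's theorem identifies $\Tr_\Lambda(N)$ with the simplex of $\Lambda$-invariant probability measures on the dual group $\widehat N$.
\end{enumerate}
\end{example}

We will often use the mean ergodic theorem in the following form: in a unitary representation, the projection of a vector onto the invariant vectors is the element of least norm in the closed convex hull of its orbit.

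\subsection{Second moments}

Fix a pair $(N,\Lambda)$. For $x\in\cc[N]$ and $\tau\in\Tr_\Lambda(N)$, set
\[
Q_x(\tau)=\int_{\Ch_\Lambda(N)}|\rho(x)|^2\,dm_\tau(\rho).
\]
The space $L^2(M_\tau)$ embeds equivariantly in $\int^\oplus L^2(M_\rho)\,dm_\tau(\rho)$, whose invariant vectors are the scalar-valued fields. So $Q_x(\tau)$ is the squared norm of the projection of $x$ onto the invariant vectors of $L^2(M_\tau)$. By the mean ergodic theorem, it is the infimum of $\tau(y^*y)$ over $y$ in the convex hull of $\Lambda x$. In particular, $Q_x$ is upper semicontinuous.

For $x=\sum_g x_gg$ and a function $\sigma$ on $N$, write $\sigma x=\sum_g\sigma(g)x_gg$.

\begin{proposition} \label{prop:ideal}
If $Q_x$ is continuous on $\Tr_\Lambda(N)$, then so is $Q_{\sigma x}$ for every $\sigma\in\Tr_\Lambda(N)$.
\end{proposition}

\begin{proof}
Let $(v_g)$ be the canonical unitaries of $M_\sigma$ and put $v_g^0=v_g-\sigma(g)1$. For $\tau\in\Tr_\Lambda(N)$, the assignment $g\mapsto u_g\otimes v_g$ embeds $L^2(M_{\tau\sigma})$ equivariantly in
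\[
L^2(M_\tau)\otimes L^2(M_\sigma)=L^2(M_\tau)\oplus\big(L^2(M_\tau)\otimes1^\perp\big).
\]
The two components of $x$ are $\sigma x$ and $\sum_gx_gu_g\otimes v_g^0$. Therefore,
\[
Q_x(\tau\sigma)=Q_{\sigma x}(\tau)+\inf_c\Big\|\sum_{\gamma\in\Lambda}\sum_{g\in N}c(\gamma)x_g\,u_{\gamma(g)}\otimes v^0_{\gamma(g)}\Big\|^2,
\]
where $c$ ranges over the finitely supported probability measures on $\Lambda$. Both terms on the right are infima of continuous functions of $\tau$, and the left-hand side is continuous. Two upper semicontinuous functions with a continuous sum are both continuous.
\end{proof}

\section{Tracial weights} \label{section:weights}

\begin{definition} \label{def:delta}
For $\theta\in(0,1)$, let $\Delta_\theta$ be the metrisable Choquet simplex whose extreme points are distinct points $a,b,\tau_1,\tau_2,\dots$ satisfying
\[
\lim_{n\to\infty}\tau_n=\tau_\infty:=\theta a+(1-\theta)b.
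\]
\end{definition}

Concretely, $\Delta_\theta$ is the state space of the space of real sequences $(s_a,s_b,s_1,s_2,\dots)$ with $s_n\to\theta s_a+(1-\theta)s_b$. The description determines it up to affine homeomorphism. Indeed, the barycentre map exhibits any such simplex as the quotient of $\prob(\{a,b,\tau_1,\dots,\tau_\infty\})$ in which two measures are identified when they differ by a multiple of $\delta_{\tau_\infty}-\theta\delta_a-(1-\theta)\delta_b$.

\begin{theorem} \label{thm:weights}
If $\Tr_\Lambda(N)\cong\Delta_\theta$ for some pair $(N,\Lambda)$, then $\theta$ or $1-\theta$ is the reciprocal of a prime power.
\end{theorem}

The proof occupies this section. We fix such a pair and regard $a,b,\tau_n,\tau_\infty$ as traces on $N$.

\subsection{An idempotent}

\begin{proposition} \label{prop:constant}
Every $\sigma\in\Tr_\Lambda(N)$ is constant on the set
\[
\Sigma=\{g\in N\mid a(g)\ne b(g)\}.
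\]
\end{proposition}

\begin{proof}
Let $x\in\cc[N]$ satisfy $a(x)=b(x)$. Then $Q_x(\rho)=|\rho(x)|^2$ for every $\rho$ in the compact set $\{a,b,\tau_1,\dots,\tau_\infty\}$. The composite of $Q_x$ with the quotient map above is thus integration of a continuous function, so $Q_x$ is continuous. By Proposition~\ref{prop:ideal},
\[
|\tau_\infty(\sigma x)|^2=\lim_{n\to\infty}Q_{\sigma x}(\tau_n)=Q_{\sigma x}(\tau_\infty)=\theta|a(\sigma x)|^2+(1-\theta)|b(\sigma x)|^2.
\]
Strict convexity gives $a(\sigma x)=b(\sigma x)$. The functional $(a-b)\sigma$ therefore vanishes on the kernel of $a-b$, and so is a scalar multiple of $a-b$.
\end{proof}

Write $\val(\sigma)$ for the value of $\sigma$ on $\Sigma$. This is a continuous affine function of $\sigma$, and it is real because $\Sigma=\Sigma^{-1}$. Interchanging $a$ with $b$, and $\theta$ with $1-\theta$, we may assume that $\val(a)>\val(b)$.

Set $M=M_{\tau_\infty}$. Its fixed point algebra is spanned by two complementary projections $z_a$ and $z_b$, and the formulae $a=\theta^{-1}\tau_\infty(z_a\,\cdot\,)$ and $b=(1-\theta)^{-1}\tau_\infty(z_b\,\cdot\,)$ extend $a$ and $b$ to $M$. The normal tracial functional
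\[
\omega=\frac{a-b}{\val(a)-\val(b)}
\]
satisfies $\omega(u_g)=1_\Sigma(g)$, and $\omega=\tau_\infty(z\,\cdot\,)$ for an invertible central element $z$.

\subsection{A finite group}

Let $\mathcal T$ be the weak closure of $\{u_g\mid g\in N\}$ in $M$. It is a weakly compact, $\Lambda$-invariant semigroup of contractions that is closed under adjoints, and $\omega(\mathcal T)\subseteq\{0,1\}$. The discreteness of $\mathcal T$, and its use in producing cosets, come from the proof of the idempotent theorem \cite{Host}.

\begin{proposition} \label{prop:discrete}
The set $\mathcal T$ is uniformly discrete for $\|\cdot\|_2$. It contains an element $t$ with $\omega(t)=1$ whose $\Lambda$-orbit is finite.
\end{proposition}

\begin{proof}
Let $s\ne s'$ in $\mathcal T$. As $z$ is invertible, there is $g\in N$ with $\omega(u_gs)\ne\omega(u_gs')$. Hence, $1=|\omega(u_g(s-s'))|\le\|z\|_2\|s-s'\|_2$.

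Now choose $t$ of least $2$-norm in the nonempty, weakly compact, invariant set $\{s\in\mathcal T\mid\omega(s)=1\}$. The $2$-norm is constant on the weak closure of $\Lambda t$, so the weak and norm topologies agree there. This closure is then compact and discrete, hence finite.
\end{proof}

Let $\Lambda_0\le\Lambda$ be a normal subgroup of finite index that fixes $t$. If $p\in M^{\Lambda_0}$ is a nonzero projection, then $\sum_{\gamma\in\Lambda/\Lambda_0}\gamma(p)$ lies in $M^\Lambda$ and dominates $z_a$ or $z_b$. Thus, $\tau_\infty(p)\ge\min\{\theta,1-\theta\}/[\Lambda:\Lambda_0]$, and so $M^{\Lambda_0}$ is finite dimensional. It follows that
\[
\mathcal T_0=\mathcal T\cap M^{\Lambda_0}
\]
is a finite, $\Lambda$-invariant $^*$-semigroup containing $1$ and $t$. Its positive elements have only finitely many distinct powers, so they are projections.

Let $f$ be minimal among the nonzero projections of $\mathcal T_0$. Let $\Lambda_1\le\Lambda$ be its stabiliser, $r=[\Lambda:\Lambda_1]$, and $f=f_1,\dots,f_r$ its orbit. Each $f_if_jf_i$ is $0$ or $f_i$, so by minimality the $f_i$ are pairwise orthogonal. Their sum is $z_a$, $z_b$ or $1$. Also by minimality, each element $w$ of
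\[
W=f\mathcal T_0f\setminus\{0\}
\]
satisfies $w^*w=f$. So $W$ is a finite group of unitaries in $fMf$, on which $\Lambda_1$ acts by automorphisms. Put $q=|W|$ and
\[
L=\{g\in N\mid u_gf\in W\},\qquad H=\{g\in N\mid u_gf=f\}.
\]

\begin{proposition} \label{prop:coset}
The sets $H$ and $L$ are $\Lambda_1$-invariant subgroups of $N$, and:
\begin{enumerate}[(i)]
\item \label{it:c1} $g\mapsto u_gf$ is a homomorphism of $L$ onto $W$ with kernel $H$, and $P_H=f$ in $M$;
\item \label{it:c2} if $g\in L$ and $\omega(u_gf)=1$, then $\tau(u_gP_H)=\val(\tau)$ for every $\tau\in\Tr_\Lambda(N)$;
\item \label{it:c3} if $P$ is one of $P_H$, $P_L$, $P_H-P_L$ and $\tau_\infty(P)<1/r$, then $P=0$ in $M_{\tau_n}$ for all sufficiently large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{it:c1} If $u_gf=w\in W$, then $u_gfu_g^*=ww^*=f$. So $L$ is a subgroup and the map is a homomorphism with kernel $H$. Invariance under $\Lambda_1$ is clear. Given $w\in W$, choose $g_j\in N$ with $u_{g_j}\to w$ weakly. Then,
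\[
\|u_{g_j}f-w\|_2^2=2\tau_\infty(f)-2\operatorname{Re}\tau_\infty(w^*u_{g_j}f)\longrightarrow0,
\]
so $u_{g_j}f=w$ eventually by Proposition~\ref{prop:discrete}. This proves surjectivity. Taking $w=f$ shows that $f$ is a weak limit of unitaries $u_h$ with $h\in H$, whence $fP_H=P_H$. Since $f\le P_H$ by the definition of $H$, we have $P_H=f$.

\eqref{it:c2} Apply the mean ergodic theorem to left multiplication by $H$ on $L^2(M_{(\tau+\tau_\infty)/2})$. This gives convex combinations $c_j=\sum_{h\in H}c_j(h)h$ that converge to $P_H$ in both $L^2(M_\tau)$ and $L^2(M)$. Then,
\[
\sum_{h\in H}c_j(h)1_\Sigma(gh)\longrightarrow\omega(u_gf)=1.
\]
As $\tau$ is bounded and equals $\val(\tau)$ on $\Sigma$, we get $\tau(u_gP_H)=\lim_j\sum_hc_j(h)\tau(gh)=\val(\tau)$.

\eqref{it:c3} Let $A\in\cc[N]$ be the average of a set of coset representatives for $H$ in $L$. In every $M_\tau$ we have $P=P_Hx$, where $x$ is $e$, $A$ or $e-A$, respectively. So $\tau(P)=\|P_Hx\|_2^2$ is the infimum of $\tau(x^*c^*cx)$ over $c$ in the convex hull of $H$. It is therefore upper semicontinuous in $\tau$, and $\tau_n(P)<1/r$ for large $n$. On the other hand, $P$ is fixed by $\Lambda_1$ and $\tau_n$ is extreme, so in $M_{\tau_n}$ we have
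\[
P\le\sum_{\gamma\in\Lambda/\Lambda_1}\gamma(P)=r\tau_n(P)1.
\]
For large $n$, this forces $P=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
If $\sum_if_i=z_b$, then $\omega(f)<0$, which is impossible. Suppose that $\sum_if_i=z_a$. Then $\omega(f)>0$, so $\omega(f)=1$, and $\tau_\infty(P_H)=\theta/r$. By parts \eqref{it:c2} and \eqref{it:c3} of Proposition~\ref{prop:coset}, we have $\val(\tau_n)=\tau_n(P_H)=0$ for large $n$, while $\val(\tau_\infty)=\theta/r$. This contradicts continuity of $\val$. Hence, $\sum_if_i=1$, and
\[
a(f)=b(f)=1/r.
\]
Since $1=\omega(t)=\sum_i\omega(f_itf_i)$ and $\Lambda$ permutes the $f_i$ transitively, there is $w_0\in W$ with $\omega(w_0)=1$.

If $x\in fMf$ is fixed by $\Lambda_1$, then $x=f\sum_{\gamma\in\Lambda/\Lambda_1}\gamma(x)$. Consequently,
\begin{equation} \label{eqn:fixed}
(fMf)^{\Lambda_1}=\cc z_af\oplus\cc z_bf.
\end{equation}
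The projection $P_L=\frac1q\sum_{w\in W}w$ belongs to this algebra and has $\omega(P_L)>0$. The only possibility is that
\[
P_L=z_af\quad\text{and}\quad P_H-P_L=z_bf.
\]
These have traces $\theta/r$ and $(1-\theta)/r$, both smaller than $1/r$. By \eqref{it:c3}, $P_H=0$ in $M_{\tau_n}$ for large $n$. Applying \eqref{it:c2} to a preimage of $w_0$ gives $\val(\tau_n)=0$ for large $n$, and so $\val(\tau_\infty)=0$.

Let $w\in W$. From $wP_L=P_L$ we get $a(w)=1/r$. If $\omega(w)=0$, then also $b(w)=1/r$, so $\tau_\infty(w)=\tau_\infty(f)$ and $w=f$. Every $w\ne f$ thus has $\omega(w)=1$, and \eqref{it:c2} gives
\begin{equation} \label{eqn:orthogonal}
\tau_\infty(w)=\val(\tau_\infty)=0\quad\text{for every }w\in W\setminus\{f\}.
\end{equation}
Therefore, $\theta/r=\tau_\infty(P_L)=1/(qr)$, that is, $\theta=1/q$.

Finally, \eqref{eqn:orthogonal} shows that the elements of $W$ are orthogonal in $L^2(M)$. The sums over the $\Lambda_1$-orbits in $W$ are then linearly independent, so by \eqref{eqn:fixed} there are at most two orbits. All nonidentity elements of $W$ therefore have the same order. This order must be prime, and $q>1$ is a power of it by Cauchy's theorem.
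\end{proof}

\section{Tracial models} \label{section:models}

\subsection{Layered groups}

For the constructions, we arrange that there are so few orbits that all invariant traces can be listed.

\begin{definition} \label{def:layer}
Let $I$ be a countable totally ordered set. A \emph{layering} of a pair $(N,\Lambda)$ over $I$ consists of a subgroup $D\le N$ and a partition of $D\setminus\{e\}$ into $\Lambda$-orbits $(O_i)_{i\in I}$ such that:
\begin{enumerate}[1.]
\item $D_J=\{e\}\cup\bigcup_{i\in J}O_i$ is a subgroup for every (possibly empty) initial segment $J\subseteq I$;
\item $D_{<i}$ has infinite index in $D_{\le i}$ for every $i\in I$;
\item for every $g\in N\setminus D$ and $i\in I$, the set $\Lambda g\cap gD$ meets infinitely many cosets of $D_{<i}$.
\end{enumerate}
\end{definition}

\begin{proposition} \label{prop:layer}
Given a layering, $\Ch_\Lambda(N)$ consists of the extreme invariant traces of $N/D$ together with the functions $1_{D_J}$ for initial segments $J\ne I$.
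\end{proposition}

\begin{proof}
Let $\sigma\in\Ch_\Lambda(N)$. Its value $c_i$ on $O_i=O_i^{-1}$ is real. Choose $h_1,h_2,\ldots\in O_i$ in distinct cosets of $D_{<i}$, and let $\xi$ be a weak limit point of $(u_{h_k})$ in $L^2(M_\sigma)$. For $h\in D_{\le i}$, we have $h^{-1}h_k\in O_i$ for all but at most one $k$, so $\langle\xi,u_h\rangle=c_i$. Since $\xi$ lies in the closed span of these $u_h$, it is $\Lambda$-invariant, and so $\xi=c_i1$. Taking $h\in O_i$ gives $c_i=c_i^2$. As $O_i$ generates $D_{\le i}$, the set $J=\{i\mid c_i=1\}$ is an initial segment, and $\sigma|_D=1_{D_J}$.

If $J=I$, then $\sigma$ factors through $N/D$. Otherwise, take $i\notin J$ and $g\notin D$, and choose $g_1,g_2,\ldots\in\Lambda g\cap gD$ in distinct cosets of $D_{<i}$. The vectors $u_{g_k}$ are orthonormal and all have inner product $\sigma(g)$ with $1$. So $\sigma(g)=0$ by Bessel's inequality (a familiar device; cf.\ \cite{Bekka}), and $\sigma=1_{D_J}$.

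Conversely, the traces that factor through $N/D$ form a face. For $J\ne I$, the measure representing the invariant trace $1_{D_J}$ is concentrated on extreme points that agree with it on $D$, because all extreme points are $\{0,1\}$-valued there. The only candidate is $1_{D_J}$ itself.
\end{proof}

\begin{example} \label{ex:abelian}
Let $p$ be prime, let $E$ be a finite-dimensional vector space over $\ff_p$ (possibly zero), and let $V_i$, $i\in I$, be countably infinite ones. Set $D=\bigoplus_{i\in I}V_i$ and $N=D\oplus E$. Let $O_i$ consist of the vectors in $D$ whose last nonzero coordinate is the $i$th. Any two elements of $O_i$, or of $N\setminus D$, are related by a triangular linear automorphism that preserves every $D_J$. Choosing one such automorphism for each two elements generates a countable group $\Lambda$, for which we have a layering.

By Example~\ref{ex:pairs}, $\Tr_\Lambda(N)$ is the simplex of invariant measures of an algebraic action. It is also $T(\cs_r(N\rtimes F(\nn)))$, where $F(\nn)$ acts through a surjection onto $\Lambda$, since the amenable radical of this semidirect product is $N$.
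\end{example}

For full group $\cs$-algebras, the layers have to be conjugacy classes. We obtain this from a filtered version of the Higman--Neumann--Neumann construction of an infinite group with two conjugacy classes \cite{HNN}.

\begin{proposition} \label{prop:hnn}
For every countable group $Q$ and countable totally ordered set $I$, there is a countable group $G$ with a layering over $I$, relative to its inner automorphisms, such that $G/D\cong Q$ and each $O_i$ is a conjugacy class of $D$.
\end{proposition}

\begin{proof}
Adjoin a largest element $\infty$ to $I$. By a \emph{stage} we mean a countable group $G$ with surjective homomorphisms $\pi_i\colon G\to G_i$ for $i\in I\cup\{\infty\}$, where $G_\infty=Q$, such that:
\begin{enumerate}[(a)]
\item \label{it:s1} every $g\ne e$ has a \emph{level} $\ell(g)\in I\cup\{\infty\}$, with $\pi_i(g)\ne e$ if and only if $i\le\ell(g)$;
\item \label{it:s2} $\pi_i(\ker\pi_\infty)$ is torsion free for every $i$.
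\end{enumerate}
We set $\ell(e)=-\infty$. The initial stage is $Q*F(I)$, with free generators $(x_i)_{i\in I}$, where $\pi_i$ kills the $x_j$ with $j<i$. Here \eqref{it:s1} holds because each element involves finitely many generators, and \eqref{it:s2} because torsion elements of $G_i$ are conjugate into $Q$.

Let $G$ be a stage and let $g,h\in G$, possibly equal, have the same level $j\in I$. We will embed $G$, preserving levels and the map to $Q$, in a stage $G'$ that contains an element $s$ of level $j$ with $sgs^{-1}=h$. For $i\le j$, the elements $\pi_i(g)$ and $\pi_i(h)$ have infinite order, so we can form the HNN extension
\[
G_i'=\langle G_i,s\mid s\pi_i(g)s^{-1}=\pi_i(h)\rangle.
\]
For $i>j$, put $G_i'=G_i$. Extend $\pi_i$ to $\pi_i'\colon G*\langle s\rangle\to G_i'$ by sending $s$ to $s$ if $i\le j$ and to $e$ otherwise. The kernels of these maps increase with $i$, and we let $G'$ be the quotient by their intersection. Torsion elements of an HNN extension are conjugate into the base group, so \eqref{it:s2} persists.

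For \eqref{it:s1}, we must show that for every word $w=y_0s^{\pm1}y_1\cdots s^{\pm1}y_m$ with $y_k\in G$, the initial segment $J(w)=\{i\mid\pi_i'(w)\ne e\}$ is empty or has a largest element. We induct on $m$, the case $m=0$ being clear. Above $j$, the set $J(w)$ agrees with $J(y_0\cdots y_m)$, so we may assume that it contains no $i>j$. For $i\le j$, an \emph{$i$-pinch} is a subword $sy_ks^{-1}$ with $\pi_i(y_k)\in\langle\pi_i(g)\rangle$, or $s^{-1}y_ks$ with $\pi_i(y_k)\in\langle\pi_i(h)\rangle$. By Britton's lemma \cite[Section IV.2]{LS}, $i\in J(w)$ if $w$ has no $i$-pinch. We are therefore done unless there is a $j$-pinch.

A $j$-pinch $sy_ks^{-1}$ has $\pi_j(y_k)=\pi_j(g^n)$ for a unique $n\in\zz$, and we call $\ell(y_kg^{-n})<j$ its \emph{depth}. Define the depth of the other kind of $j$-pinch in the same way, using $h$. Choose a $j$-pinch of least depth $c$ and replace it by $h^n$ (respectively, $g^n$), obtaining a shorter word $w'$. Then $\pi_i'(w)=\pi_i'(w')$ for every $i>c$. If $c=-\infty$, then $J(w)=J(w')$. Otherwise, $w$ has no $c$-pinch, as this would be a $j$-pinch of depth less than $c$, and so $J(w)=J(w')\cup\{i\mid i\le c\}$. This completes the induction.

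Now iterate, enumerating the tasks so that every $(g,h)$ with $\ell(g)=\ell(h)\in I$ that appears at some stage is treated infinitely often. Let $G$ be the union of the stages, $D$ the kernel of the map to $Q$ and $O_i$ the set of elements of level $i$. The sets $D_J$ are normal subgroups, and $O_i$ is a conjugacy class of $D$. The index of $D_{<i}$ in $D_{\le i}$ is infinite by \eqref{it:s2}. Lastly, let $g\notin D$ and $i\in I$, and let $s\in D$ be a letter adjoined for $(x_i,x_i)$ after $g$ has appeared. Since $\pi_i(g)\notin\langle\pi_i(x_i)\rangle$, Britton's lemma shows that the conjugates $s^ngs^{-n}\in gD$, $n\in\nn$, are distinct modulo $D_{<i}$.
\end{proof}

\subsection{Realisation}

Together with Theorem~\ref{thm:weights} and Example~\ref{ex:pairs}, the following proves Theorem~\ref{thmA}.

\begin{theorem} \label{thm:models}
Let $\Delta$ be either $\prob(X)$, for a nonempty zero-dimensional compact metrisable space $X$, or $\Delta_{1/q}$, for a prime power $q$. Then, $\Delta$ is the trace space of the full $\cs$-algebra of a countable group, the trace space of the reduced $\cs$-algebra of a countable group, and the simplex of invariant measures of an algebraic action.
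\end{theorem}

\begin{proof}
Embed $X$ as a nowhere dense subset of $\rr$, and let $I$ be the set of bounded components of $\rr\setminus X$, ordered from left to right. The map
\[
x\longmapsto J(x)=\{i\in I\mid i\text{ lies to the left of }x\}
\]
is a continuous injection $X\to\{0,1\}^I$. Its range consists of all initial segments: the empty one is $J(\min X)$, and any other is $J(x)$ for $x$ the supremum of the union of its members. Use Example~\ref{ex:abelian} with $E=0$, or Proposition~\ref{prop:hnn} with $Q$ trivial. By Proposition~\ref{prop:layer}, $x\mapsto1_{D_{J(x)}}$ is a homeomorphism onto the extreme boundary, so the simplex is $\prob(X)$.

For $\Delta_{1/q}$, we take $I=\nn$. The traces $1_{D_J}$ with $J\ne I$ then form a sequence converging to $1_D$. So it suffices for $N/D$ to have finitely many extreme invariant traces, including two, $a$ and $b$, with
\begin{equation} \label{eqn:regular}
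1_{\{e\}}=\tfrac1q\,a+\big(1-\tfrac1q\big)b.
\end{equation}
Any others can be absorbed into the sequence. In Example~\ref{ex:abelian}, take $E=\ff_q$. As $\Lambda$ is transitive on $E\setminus\{0\}$, the extreme invariant traces of $E$ are $a=1$ and $b=(q1_{\{0\}}-1)/(q-1)$, as required.

For the full $\cs$-algebra, it remains to find a group $Q$ with finitely many characters that satisfies \eqref{eqn:regular}, and then to apply Proposition~\ref{prop:hnn}. A preliminary application of that proposition, over a one-point set, gives a group $R$ with $R/\Gamma\cong\ff_q^\times$, where $\Gamma$ is an infinite group with two conjugacy classes. By Proposition~\ref{prop:layer}, $R$ has finitely many characters and $1_{\{e\}}$ is one of them, so its nontrivial conjugacy classes are infinite. Let $Q=\ff_q\rtimes R$, where $R$ acts by multiplication through $\ff_q^\times$.

Let $\sigma$ be a character of $Q$ that does not factor through $R$. Then the central projection $P_{\ff_q}\in M_\sigma$ is zero. So the spectral projections associated with the nontrivial homomorphisms $\ff_q\to\TT$ sum to $1$. Any $g\notin\ff_q\times\Gamma$ permutes these homomorphisms without fixed points, whence $\sigma(g)=0$. The subgroup $\ff_q\times\Gamma$ consists of four conjugacy classes of $Q$, and distinct characters are linearly independent, so there are at most four such $\sigma$. Thus, $\Ch(Q)$ is finite. The finite conjugacy classes of $Q$ are $\{e\}$ and $\ff_q\setminus\{0\}$. The centre of its group von Neumann algebra is therefore spanned by $P_{\ff_q}$ and $1-P_{\ff_q}$, of traces $1/q$ and $1-1/q$, and this gives \eqref{eqn:regular}.
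\end{proof}

\section{Tracial boundaries} \label{section:boundaries}

In this section, $G$ is a countable group and $X=\Ch(G)$. The word `irreducible' always refers to a finite-dimensional unitary representation $\kappa$. We write $d_\kappa$ for its dimension and $\chi_\kappa\in X$ for its normalised trace.

\subsection{Multiplying characters}

For $\tau\in X$, let $\spec(\tau)$ be the set of classes of nontrivial irreducibles that occur in the conjugation representation of $G$ on $L^2(M_\tau)$. Taking adjoints shows that $\spec(\tau)$ is closed under complex conjugation. For irreducible $\rho$, the set $\spec(\chi_\rho)$ consists of the nontrivial constituents of $\rho\otimes\overline\rho$. For a nontrivial irreducible $\kappa$, set
\[
E_\kappa=\{\tau\in X\mid\chi_\kappa\tau\ge\tau/d_\kappa\}.
\]
This is closed in $X$. If $\tau\in E_\kappa$ and $\chi_\kappa\tau$ is a character, then $\chi_\kappa\tau=\tau$ by extremality. In particular, $1\notin E_\kappa$.

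The first part of the next result is the usual weak mixing argument. The norm estimate in the second is the one used for ergodic actions in \cite{HLS}.

\begin{proposition} \label{prop:spec}
Let $\tau,\sigma\in X$.
\begin{enumerate}[(i)]
\item \label{it:p1} If $\spec(\tau)\cap\spec(\sigma)=\emptyset$, then $\tau\sigma\in X$.
\item \label{it:p2} If $\kappa\in\spec(\tau)$, then $\tau\in E_\kappa$. Every unit vector in a copy of $\kappa$ in $L^2(M_\tau)$ belongs to $M_\tau$ and has operator norm at most $\sqrt{d_\kappa}$.
\item \label{it:p3} For every irreducible $\rho$, multiplication by $\chi_\rho$ maps some neighbourhood of $1$ in $X$ injectively into $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{it:p1} The centre of $M_{\tau\sigma}$ embeds in the invariant vectors of $L^2(M_\tau)\otimes L^2(M_\sigma)$. The invariant vectors in each factor are scalar. A nonzero invariant vector in $1^\perp\otimes1^\perp$ would be a Hilbert--Schmidt intertwiner, and would give an element of $\spec(\tau)\cap\spec(\sigma)$.

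\eqref{it:p2} Let $d=d_\kappa$ and let $\xi_1,\dots,\xi_d$ be any orthonormal basis of the copy, so that $u_g\xi_ju_g^*=\sum_i\kappa_{ij}(g)\xi_i$. The element $\sum_j\xi_j\xi_j^*\in L^1(M_\tau)$ is invariant, hence equal to $d1$. This gives the norm bound. The row $v=d^{-1/2}(\xi_1,\dots,\xi_d)$ satisfies $vv^*=1$ and $u_gv=vU_g$, where $U_g=\kappa(g)\otimes u_g\in M_d(\cc)\otimes M_\tau$. So the projection $v^*v$ commutes with every $U_g$, and
\[
\chi_\kappa(g)\tau(g)-\tau(g)/d=(\mathrm{tr}_d\otimes\tau)\big((1-v^*v)U_g\big)
\]
is a positive definite function of $g$.

\eqref{it:p3} By \eqref{it:p1} and \eqref{it:p2}, $\chi_\rho\tau\in X$ for all $\tau$ outside the finitely many closed sets $E_\kappa$ with $\kappa\in\spec(\chi_\rho)$. Write $|\chi_\rho|^2=d_\rho^{-2}1+\psi$, where $\psi$ is a nonnegative combination of the corresponding $\chi_\kappa$. If injectivity fails on every neighbourhood of $1$, then there are characters $\sigma_n\ne\sigma_n'$, both tending to $1$, with
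\[
d_\rho^{-2}\sigma_n+\psi\sigma_n=d_\rho^{-2}\sigma_n'+\psi\sigma_n'.
\]
Comparing the masses of the representing measures at $\sigma_n$ gives $\psi\sigma_n'\ge d_\rho^{-2}\sigma_n$. In the limit, $\psi\ge d_\rho^{-2}1$. But the measure representing $\psi$ has no mass at $1$.
\end{proof}

A \emph{Cook continuum} is a metrisable continuum $Y$, with more than one point, such that every continuous map from a subcontinuum into $Y$ is either constant or the inclusion. These exist \cite{Cook}, and can be taken to be arc-like and hence one-dimensional \cite{Mackowiak}. The following therefore completes the proof of Theorem~\ref{thmC}.

\begin{corollary} \label{cor:cook}
The space $\Ch(G)$ is never a Cook continuum.
\end{corollary}

\begin{proof}
Suppose that $X$ is one, and let $\rho$ be irreducible. By boundary bumping, the neighbourhood in Proposition~\ref{prop:spec}\eqref{it:p3} contains a nondegenerate subcontinuum through $1$. Multiplication by $\chi_\rho$ is injective on this subcontinuum, so is the inclusion, and $\chi_\rho=1$. Thus, every $\spec(\tau)$ is empty, and $X$ is closed under products. For $\tau\ne1$, multiplication by $\tau$ moves $1$ to $\tau$, so it is the constant map with value $\tau$. Any two characters $\tau,\sigma\ne1$ then satisfy $\tau=\tau\sigma=\sigma$, which is absurd.
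\end{proof}

\subsection{A finiteness principle}

For manifolds, we will have to control infinitely many irreducibles with finitely many of the sets $E_\kappa$. The next result does this. It is an analogue of the fact, going back to Jordan's theorem and to \cite{Turing}, that a compact simple Lie group cannot be approximated by finite subgroups. When $G$ maps densely to a compact group $K$, we regard the irreducibles of $K$ as irreducibles of $G$.

\begin{proposition} \label{prop:jordan}
Suppose that $G$ maps densely to a compact, connected simple Lie group $K$. There is a finite set $F$ of nontrivial irreducibles of $K$ with the following property: if $\tau\in X$ and $\spec(\tau)$ contains an irreducible of $K$, then it contains a member of $F$.
\end{proposition}

\begin{proof}
Identify the Lie algebra $\mathfrak k$ with its dual via an invariant inner product, and write $k\lambda$ for the adjoint action. In a unitary representation $\pi$, each $Y\in\mathfrak k$ gives a self-adjoint operator $\widehat Y=-i\,d\pi(Y)$. Let $V_\lambda$ be the irreducible with highest weight $\lambda\ne0$, and $v$ a unit highest weight vector. We first note that there is $c>0$, depending only on $K$, with the following property. If $|Y|=1$, $k\in K$ and $Z$ is distributed according to the spectral measure of $\widehat Y$ at $kv$, then
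\begin{equation} \label{eqn:hoeffding}
\mathbb P\big(|Z-\langle k\lambda,Y\rangle|\ge t|\lambda|\big)\le2e^{-ct^2|\lambda|}\quad\text{for every }t>0.
\end{equation}
To see this, replace $Y$ by $k^{-1}Y$ to assume that $k=e$. As a $\mathfrak k$-module, $V_\lambda$ embeds in a tensor product of $O(|\lambda|)$ fundamental representations, with $v$ going to an elementary tensor. So $Z$, which has mean $\langle\lambda,Y\rangle$, is a sum of $O(|\lambda|)$ independent, uniformly bounded variables, and \eqref{eqn:hoeffding} is Hoeffding's inequality \cite{Hoeffding}.

Only finitely many weights have norm below a given bound. So if the proposition fails, there is a sequence of characters $\tau$ such that $|\lambda|\to\infty$, where $V_\lambda$ is an irreducible of $K$ in $\spec(\tau)$ with $|\lambda|$ least. We suppress the index of the sequence, and may assume that $\lambda/|\lambda|$ converges to some $\nu$. Put $V=V_\lambda$ and $d=\dim V$. By Weyl's formula, $d$ is bounded by a polynomial in $|\lambda|$.

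Let $\Phi\colon V\to L^2(M_\tau)$ be an isometric intertwiner. By Proposition~\ref{prop:spec}\eqref{it:p2}, the formula $\Psi(\overline{x}\otimes y)=\Phi(x)^*\Phi(y)$ defines an intertwiner $\Psi\colon\overline V\otimes V\to L^2(M_\tau)$ of norm at most $d^{3/2}$. Set $\eta_k=\overline{kv}\otimes v$ and
\[
h(k)=\|\Psi(\eta_k)\|_2^2=\tau\big(\Phi(kv)\Phi(kv)^*\,\Phi(v)\Phi(v)^*\big)\quad\text{for }k\in K.
\]
The span of $\Phi(V)\Phi(V)^*$ is a quotient of $V\otimes\overline V$, so by density of $G$ it is a unitary $K$-module. The function $h\ge0$ is the matrix coefficient of its vector $\Phi(v)\Phi(v)^*$, whose invariant component is $1$. Hence, $\int_Kh=1$. All nontrivial constituents of this module lie in $\spec(\tau)$, so have highest weights of norm at least $|\lambda|$. It follows that the probability measures $h(k)\,dk$ converge weakly to Haar measure. We will contradict this by showing that $h\to0$ uniformly on the open set
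\[
\Omega=\big\{k\in K\;\big|\;\tfrac14<|k\nu-\nu|<\tfrac13\big\},
\]
which is nonempty because $K$ is connected and $\int_Kk\nu\,dk=0$.

Far enough along the sequence, $|\lambda|/5\le|k\lambda-\lambda|\le|\lambda|/2$ for all $k\in\Omega$. Let $\Pi_\mu$ be the projection onto the $V_\mu$-isotypic component of $\overline V\otimes V$. By minimality of $|\lambda|$, we have $\Psi\Pi_\mu=0$ whenever $0<|\mu|<|\lambda|$. Therefore,
\[
h(k)\le d^3\Big(\|\Pi_0\eta_k\|^2+\sum_{|\mu|\ge|\lambda|}\|\Pi_\mu\eta_k\|^2\Big).
\]
For $Y=\lambda/|\lambda|$, the vector $v$ is an eigenvector of $\widehat Y$ with eigenvalue $|\lambda|$, whereas $\langle k\lambda,Y\rangle\le(1-\frac1{50})|\lambda|$ for $k\in\Omega$. By \eqref{eqn:hoeffding},
\[
\|\Pi_0\eta_k\|^2\le|\langle kv,v\rangle|^2\le2e^{-c|\lambda|/2500}.
\]
Now let $|\mu|\ge|\lambda|$, and let $R_\mu$ be the projection onto the highest weight vectors of weight $\mu$. By Schur's lemma, $\Pi_\mu=\dim V_\mu\int_KlR_\mu l^{-1}\,dl$. The range of $lR_\mu l^{-1}$ lies in the eigenspace of $\widehat Y$ for the eigenvalue $|\mu|$, where $Y=l\mu/|\mu|$. The spectral measure of $\widehat Y$ at $\eta_k$ is the law of a difference of two independent variables as in \eqref{eqn:hoeffding}, whose means differ by at most $|\lambda|/2$. For the difference to equal $|\mu|$, one of them must deviate from its mean by at least $|\lambda|/4$. Hence,
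\[
\|\Pi_\mu\eta_k\|^2\le4\,e^{-c|\lambda|/16}\dim V_\mu.
\]
The dimensions of the $V_\mu$ that occur sum to at most $d^2$. So $\sup_\Omega h$ is bounded by a polynomial in $|\lambda|$ times a decaying exponential, and tends to zero.
\end{proof}

\subsection{Manifolds}

We use two results about transformation groups of a connected $n$-manifold. The first is Newman's theorem that a nontrivial homeomorphism of finite order has a nowhere dense fixed point set \cite{Newman} (see also \cite[Section III.9]{Bredon}). The second is the Hilbert--Smith conjecture for $n\le3$: a compact group that acts faithfully and continuously is a Lie group \cite{MZ,Pardon}.

\begin{proposition} \label{prop:linear}
If $X$ is a closed connected manifold of positive dimension, then every irreducible of $G$ is one dimensional.
\end{proposition}

\begin{proof}
We begin by showing that
\begin{equation} \label{eqn:nolinear}
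\spec(\chi_\rho)\text{ has no one-dimensional member, for any irreducible }\rho.
\end{equation}
A one-dimensional member $\chi\ne1$ would satisfy $\chi\otimes\rho\cong\rho$, and so $\chi^{d_\rho}=1$ by taking determinants. Multiplication by $\chi$ would be a nontrivial homeomorphism of $X$ of finite order that fixes every character of the form $\chi_\rho\tau$. These characters fill a nonempty open set, by Proposition~\ref{prop:spec}\eqref{it:p3} and invariance of domain. This contradicts Newman's theorem.

Suppose that $G$ has an irreducible of dimension greater than one. Our next task is to extract an almost simple compact quotient. Let $G$ map densely to a compact Lie group $K_0$, with closed commutator subgroup $C$. For an irreducible $\rho$ of $K_0$, the commutant of $\rho(C)$ is a sum of one-dimensional subrepresentations of $\rho\otimes\overline\rho$. So $\rho|_C$ is irreducible by \eqref{eqn:nolinear}. Each irreducible of $C$ occurs in some such restriction, and hence
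\begin{equation} \label{eqn:extend}
\text{every irreducible of $C$ extends to $K_0$.}
\end{equation}
In particular, $C$ has no nontrivial one-dimensional representation. By assumption, we can take $K_0$ to be nonabelian. Then $C$ has a quotient $S$ that is a finite nonabelian simple group (if $C$ is disconnected) or a compact, connected simple Lie group with trivial centre (if $C$ is connected). The kernel of $C\to S$ is an intersection of kernels of irreducibles, so it is normal in $K_0$ by \eqref{eqn:extend}.

Let $K$ be the image of $K_0$ in $\Aut(S)$. Then $G$ maps densely to $K$, whose closed commutator subgroup is $S$, so \eqref{eqn:extend} also holds for $S\le K$. As $S$ has trivial centraliser, every nontrivial closed normal subgroup of $K$ contains $S$. Each irreducible of $K$ is therefore either one dimensional or faithful. If $S$ is connected, then $K=S$. Indeed, $K$ fixes the class of every irreducible of $S$, whereas an outer automorphism induces a nontrivial symmetry of the Dynkin diagram and so moves some dominant weight in the root lattice.

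The group $K$ has faithful irreducibles $\rho,\rho'$ with $d_\rho>d_{\rho'}$. This is clear if $S$ is connected. If $S$ is finite and its nontrivial irreducibles all had dimension $d$, then $d$ would divide $|S|\equiv1\pmod{d^2}$, forcing $d=1$. So two of them have different dimensions, and we extend these to $K$.

Let $F$ be the set of all faithful irreducibles of $K$ if $S$ is finite, and the set given by Proposition~\ref{prop:jordan} otherwise. Then
\[
U=X\setminus\bigcup_{\kappa\in F}E_\kappa
\]
is an open neighbourhood of $1$. For $\tau\in U$, Proposition~\ref{prop:spec}\eqref{it:p2} and the choice of $F$ show that $\spec(\tau)$ contains no faithful irreducible of $K$. For an irreducible $\kappa$ of $K$, all members of $\spec(\chi_\kappa)$ are faithful irreducibles of $K$, by \eqref{eqn:nolinear}. Proposition~\ref{prop:spec}\eqref{it:p1} and compactness of $X$ now give
\begin{equation} \label{eqn:sheets}
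\chi_\kappa\overline U\subseteq X\quad\text{for every irreducible $\kappa$ of $K$.}
\end{equation}
If $\tau\in\overline U\setminus U$, then $\tau\in E_\kappa$ for some faithful $\kappa$, and so $\chi_\kappa\tau=\tau$ by \eqref{eqn:sheets}. Thus, $\tau$ vanishes outside the kernel of $G\to K$, and $\chi_\rho\tau=\tau$. We can therefore define a continuous map $\Theta\colon X\to X$ by
\[
\Theta(\tau)=\begin{cases}\chi_\rho\tau&\text{if }\tau\in\overline U,\\ \tau&\text{if }\tau\notin U.\end{cases}
\]
It omits $1$, because $1\in U$ and $|\chi_\rho|$ is not identically $1$. Its degree modulo $2$ is thus zero.

On the other hand, consider the open set $O=X\setminus(\overline U\cup\chi_\rho\overline U)$. We have $\chi_{\rho'}\notin\overline U$ by \eqref{eqn:sheets}, since $|\chi_{\rho'}|^2$ is not a character. If $\chi_{\rho'}\in\chi_\rho\overline U$, then $|\chi_{\rho'}(k)|\le|\chi_\rho(k)|$ on the image of $G$ and hence on $K$. This is ruled out by
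\[
\int_K|\chi_{\rho'}|^2=d_{\rho'}^{-2}>d_\rho^{-2}=\int_K|\chi_\rho|^2.
\]
So $O\ne\emptyset$. As $\Theta^{-1}(O)=O$ and $\Theta$ is the identity there, its degree modulo $2$ is one. This is the desired contradiction.
\end{proof}

Since $\Ch(\zz^n)=\TT^n$, the following proves Theorem~\ref{thmB}. Its last step is an instance of Wallace's observation that a closed connected manifold that is a topological monoid is a group \cite{Wallace}.

\begin{theorem} \label{thm:manifold}
Suppose that $\Ch(G)$ is a closed connected $n$-manifold with $n\ge1$, and either that $n\le3$ or that the abelianisation of $G$ is finitely generated. Then, $G\cong\zz^n$.
\end{theorem}

\begin{proof}
The compact abelian group $\widehat G=\Hom(G,\TT)$ acts continuously and faithfully on $X$ by multiplication. Under either hypothesis, it is a Lie group. So it has countably many elements of finite order, and each nontrivial closed subgroup contains a nontrivial one. By Newman's theorem and the Baire category theorem, the characters with trivial stabiliser are dense in $X$.

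Let $\tau$ be such a character. By Proposition~\ref{prop:linear}, any member of $\spec(\tau)$ lies in $\widehat G\setminus\{1\}$, and by Proposition~\ref{prop:spec}\eqref{it:p2} it fixes $\tau$. So $\spec(\tau)=\emptyset$, and $\tau X\subseteq X$. By density and compactness, $X$ is closed under multiplication.

Now let $\tau\in X$ be arbitrary. A path from $1$ to $\tau$ gives a homotopy from the identity of $X$ to multiplication by $\tau$. The latter has odd degree, so it is surjective, and $\tau\sigma=1$ for some $\sigma\in X$. Then $|\tau(g)|=1$ for every $g$, so each $u_g$ is a scalar and $\tau\in\widehat G$. Thus, $X=\widehat G$. The trace $1_{\{e\}}$ is an average of characters, so it equals $1$ on commutators, and $G$ is abelian. Its dual is a compact, connected abelian Lie group of dimension $n$, and so $G\cong\zz^n$.
\end{proof}

\begin{remark} \label{rem:hs}
The alternative hypotheses were used only to know that $\widehat G$ is a Lie group. The main theorem of the preprint \cite{OpenAI} states that every second countable locally compact group acting faithfully and continuously on a connected finite-dimensional manifold is a Lie group. Granting it, Theorem~\ref{thm:manifold} holds for every countable group and every $n$.
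\end{remark}

The arguments of this section multiply by finite-dimensional characters, which need not be traces on $\cs_r(G)$. Unlike Theorem~\ref{thmA}, they therefore do not apply to reduced algebras of nonamenable groups, and we leave the following open.

\begin{question}
Is there a metrisable Bauer simplex that is not the trace space of $\cs_r(G)$ for any countable group $G$? Is $\prob(S^2)$ an example?
\end{question}

\end{document}
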